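\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\newcommand\RR{\mathbb R}\newcommand\CC{\mathbb C}\newcommand\QQ{\mathbb Q}
\newcommand\A{\mathcal A}\newcommand\LL{\mathcal L}\newcommand\KK{\mathcal K}
\newcommand\g{\mathbf g}\newcommand\eps{\varepsilon}\newcommand\p{\partial}
\newcommand\Sign{\operatorname{Sign}}\newcommand\sign{\operatorname{sign}}
\newcommand\dist{\operatorname{dist}}\newcommand\Tr{\operatorname{Tr}}

\begin{document}
\title[$L^2$ signatures and rho invariants]
{$L^2$ signatures without the Baum--Connes assumption and homotopy invariance of rho invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

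\begin{abstract}
We prove that, for every countable group $G$, the signature of an invertible hermitian matrix over $\ell^1(G)$ lies in the image of the Baum--Connes assembly map for the full group $C^*$-algebra. The same holds with coefficients. For torsion free $G$ it follows that the spectral density function of a hermitian matrix takes integer values outside its $\ell^1$ spectrum. We deduce that the Cheeger--Gromov and the Atiyah--Patodi--Singer rho invariants are homotopy invariant for all torsion free groups, as conjectured by V.~Mathai and S.~Weinberger. They are even preserved by degree one maps which are equivalences over $\ell^1(G)$.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of M.~Atiyah \cite{At}, the von Neumann index of an elliptic operator on a Galois covering of a closed manifold equals the index on the base. To learn something new about the covering one turns to secondary invariants. The two basic ones are the $L^2$ torsion and the rho invariant of J.~Cheeger and M.~Gromov \cite{CG}. They play the roles of the modulus and the phase of a regularized determinant. M.~Braverman, A.~Carey, M.~Farber and V.~Mathai \cite{BCFM} freed the theory of the first invariant from its standing analytic assumption. The present paper does this for the main theorem about the second one.

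Lens spaces show that neither invariant is determined by the homotopy type. For rho invariants this failure was expected to come entirely from elements of finite order. S.~Weinberger \cite{We} conjectured that the rho invariants of Atiyah, Patodi and Singer \cite{APS} are homotopy invariant when the fundamental group is torsion free. Mathai \cite{Ma} made the same conjecture for the Cheeger--Gromov invariant and proved it for Bieberbach groups.

Weinberger \cite{We} and S.~Chang \cite{Ch} deduced these conjectures from the isomorphism conjecture in $L$-theory. N.~Keswani \cite{Ke} deduced them from the bijectivity of the assembly map
\[
 \mu:\ K_*^{\rm top}(G)\ \longrightarrow\ K_*(C^*G),
\]
where $C^*G$ is the full group $C^*$-algebra; see also \cite{PS,HR2}. Under assumptions of the same kind W.~L\"uck and T.~Schick \cite{LS} extended Atiyah's signature theorem to Poincar\'e complexes.

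The map $\mu$ is not surjective for infinite groups with property (T). It was found recently that the reduced algebra does not help in general: it may contain nontrivial projections even if $G$ is torsion free \cite{OA1}, see also \cite{Yu}. On the other hand, \cite{OA2} proves the Bass trace conjecture for idempotent matrices over $\ell^1(G)$, for every $G$. That theorem is the closest predecessor of ours, but it does not apply to signatures. A hermitian element of $\ell^1(G)$ may have non-real spectrum, and there is no reason for its positive spectral projection to be summable.

Our main result is Theorem~\ref{T:main}: \emph{for every countable group $G$, the signature of a hermitian matrix which is invertible over $\ell^1(G)$ lies in the image of $\mu$.} For torsion free $G$ and such a matrix $a=\sum a_g g$ this gives
\[
 \sign^{(2)}(a)\ =\ \sign\Big(\sum_g a_g\Big).
\]
We obtain the integrality of spectral density functions outside the $\ell^1$ spectrum (Corollary~\ref{C:gap}), the $L^2$ signature theorem for Poincar\'e complexes (Corollary~\ref{C:poinc}), and \emph{the conjectures of Mathai and Weinberger for all torsion free groups} (Theorem~\ref{T:rho}). In all these statements invertibility is required only over $\ell^1(G)$ and not over the group ring. We make no claim about the homotopy invariance of the $L^2$ torsion.

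The proof replaces $a$ by an operator with the same signature, acting on differential forms on a space of paths of length $L$ in $G$. The spectral gap of this operator is bounded below independently of $L$. At the same time the space of paths admits an almost equivariant map to $\ell^2(G)$, bounded away from zero, whose differential has trace norm $O((\log L)^{-1/2})$. For large $L$ this lets us localize the signature in a part of $\ell^2(G)$ on which $G$ acts properly.

Several ingredients are borrowed. Transfer by a homotopy action, together with the form on the product of a complex and its dual, comes from the work of A.~Bartels and L\"uck \cite{BL}, which develops ideas of F.~T.~Farrell and L.~Jones. The use of non-unitary operators in this subject goes back to V.~Lafforgue \cite{La}. Our paths form a piece of the Milgram--Segal model of $EG$ by step functions. The map to $\ell^2(G)$ starts from the exponential embedding of \cite{BCG}, and the localization rests on the Bott periodicity theorem of N.~Higson, G.~Kasparov and J.~Trout \cite{HKT,HK}. The new points are the estimates of Sections~\ref{S:paths} and~\ref{S:map}, which hold for every finitely generated group.

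\tableofcontents

\section{Signatures and Hilbert complexes}

This section fixes the notation and recalls the analytic signature of Higson and J.~Roe \cite{HR1}, in the quantitative form which we need.

\subsection{The signature of a hermitian element}
Let a countable group $G$ act on a separable unital $C^*$-algebra $B$. The Banach $*$-algebra $\ell^1(G,B)$ consists of the sums $a=\sum a_gu_g$ with $\|a\|_1=\sum\|a_g\|<\infty$, where $u_gbu_g^*=g(b)$. We write $B\rtimes G$ for the full crossed product and
\[
 \mu:\ K_*^{\rm top}(G;B)\ \longrightarrow\ K_*(B\rtimes G)
\]
for the assembly map. For the applications it is enough to take $B=M_n(\CC)$ with the trivial action.

If $X$ is self-adjoint, $P(X)$ denotes its spectral projection for $(0,\infty)$. The \emph{signature} of an invertible self-adjoint element $a$ of a unital $C^*$-algebra $R$ is
\[
 \Sign(a)\ =\ [P(a)]-[P(-a)]\ \in\ K_0(R).
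\]
We denote by $\LL(E)$ and $\KK(E)$ the bounded and the compact operators on a Hilbert space $E$. Two projections $p_\pm\in\LL(E)\otimes R$ whose difference lies in $\KK(E)\otimes R$ define a class $[p_+]-[p_-]\in K_0(R)$.

\subsection{Hilbert complexes}
A \emph{Hilbert complex} is a graded Hilbert space $E$ with a closed, densely defined, odd operator $\p$ such that $\p^2=0$; see \cite{BrL}. Chain maps and homotopies are always bounded and preserve the domains. The operator $D=\p+\p^*$ is self-adjoint. The complex is \emph{discrete} if $D$ has compact resolvent. This property is preserved by isomorphisms, not necessarily unitary, and by tensor products. In a discrete complex the projection $\Pi$ onto $\ker D$ is homotopic to the identity, both for $\p$ and for $\p^*$.

Let $R$ be a unital $C^*$-algebra of operators on a Hilbert space $H$. We let $\p$, $D$ and $\Pi$ act on $E\otimes H$.

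\begin{Prop}\label{P:sig}
Let $E$ be discrete and let $S=S^*\in\LL(E)\otimes R$ be a chain homotopy equivalence from $(E\otimes H,\p)$ to $(E\otimes H,-\p^*)$.
\begin{enumerate}
\item[(a)] The operators $D\pm S$ are invertible. The norms of their inverses are bounded in terms of the norms of $S$, of a homotopy inverse, and of the two homotopies.
\item[(b)] The projections $p_\pm=P(D\pm S)$ lie in $\LL(E)\otimes R$, their difference lies in $\KK(E)\otimes R$, and $[p_+]-[p_-]$ is the signature of $\Pi S\Pi\in\LL(\ker D)\otimes R$.
\end{enumerate}
\end{Prop}

\begin{proof}
The cone of $S$ has differential $Q=\left(\begin{smallmatrix}\p&0\\ S&\p^*\end{smallmatrix}\right)$. It has a contraction $k$ whose entries are universal polynomials in the data listed in (a). Since $Qk+kQ=1$ and $Q\xi\perp Q^*\xi$, we have
\[
 \|\xi\|^2\ \le\ \|k\|\,\|\xi\|\,\big(\|Q\xi\|+\|Q^*\xi\|\big)
 \ \le\ 2\|k\|\,\|\xi\|\,\|(Q+Q^*)\xi\|.
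\]
The operator $Q+Q^*$ is unitarily equivalent to $(D+S)\oplus(D-S)$. This proves (a).

The self-adjoint chain maps $S_t=(1-t)S+t\,\Pi S\Pi$ are homotopic to $S$, so all the operators $D\pm S_t$ are invertible. Their resolvents lie in $\KK(E)\otimes R$. For an invertible self-adjoint $X$ one has, as a strong principal value,
\begin{equation}\label{E:sgn}
 2P(X)-1\ =\ \frac1\pi\int_\RR (X+is)^{-1}\,ds .
\end{equation}
By the resolvent identity, the projections $P(D\pm S_t)$ are therefore norm continuous in $t$ and all agree modulo $\KK(E)\otimes R$. For $t=1$ they are equal to $P(D)+P(\pm\Pi S\Pi)$. This proves (b).
\end{proof}

\section{The complex of paths}\label{S:paths}

In this section and the next, $G$ is a group with a finite symmetric generating set $\Sigma\ni1$. We write $|g|$ for the word length and put $\dist(g,h)=|g^{-1}h|$. We fix a function $w:G\setminus\{1\}\to(0,\infty)$ with $\sum w(g)\le1$. For each integer $L\ge16$ we construct a Hilbert complex on which $G$ acts up to homotopy, with bounds independent of $L$.

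\subsection{The space of paths}
A word $\g=(g_1,\dots,g_m)$, with $m\ge0$ and all $g_j\ne1$, is \emph{admissible} if $\sum|g_j|<L$. It defines an $m$-dimensional convex polytope
\[
 P_\g=\big\{t\in\RR^m:\ t_1\le\dots\le t_m\le L,\quad t_j\ge|g_1|+\dots+|g_j|\ \text{ for all } j\big\}.
\]
A point $t\in P_\g$ represents the step function
\[
 x:[0,L)\to G,\qquad x(v)=\prod_{t_j\le v}g_j ,
\]
the product being taken in the order of the indices. Let $K$ be the set of all these functions. We call them \emph{paths}.

The facets $t_j=t_{j+1}$ and $t_m=L$ are the \emph{walls} of $P_\g$, and $\p_0P_\g$ is their union. Every path has exactly one representative lying on no wall. Each wall has a \emph{gluing map} to the polytope of a shorter word. On the wall $t_m=L$ we delete the last letter. On the wall $t_j=t_{j+1}$ we replace $g_j,g_{j+1}$ by their product, and delete this product if it equals $1$. A gluing map is a coordinate projection and does not change the path.

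\subsection{Differential forms}
A form on a polytope is \emph{piecewise smooth} if it is given by smooth forms on the closed simplices of a linear triangulation, with equal pull-backs to common faces. Let $\Omega$ be the complex of families $\omega=(\omega_\g)$ of complex valued piecewise smooth forms on the $P_\g$, such that the pull-back of $\omega_\g$ to each wall equals the pull-back of $\omega$ by the gluing map.

A map from a polytope to $K$ is \emph{piecewise affine} if on every simplex of some triangulation it lifts to an affine map to some $P_\g$. Elements of $\Omega$ can be pulled back by such maps. The result does not depend on the lifts. Indeed, we may compose a lift with gluing maps until its image is contained in no wall, and the lift so obtained is unique.

Piecewise smooth forms on a product of two polytopes can be integrated over the first factor. To see this, triangulate so that the second projection is simplicial. The fibres over a simplex are then unions of products of simplices depending linearly on the base point. In particular, piecewise affine homotopies of $K$ induce chain homotopies of $\Omega$.

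\subsection{The scalar product}
On $P_\g$ put $\p_j=\p/\p t_j$ and $V=\p_1+\dots+\p_m$. Let $|\cdot|_0$ be the norm on forms given by the Euclidean metric $\sum|g_j|\,dt_j^2$, and set
\begin{equation}\label{E:metric}
 |\omega|^2\ =\ |\omega|_0^2+|i_V\omega|_0^2 .
\end{equation}
This is the norm on forms given by another Euclidean metric, namely the one in which a covector $\alpha$ has squared length $|\alpha|_0^2+\alpha(V)^2$. In this metric $V$ has length at most $1$, however large $m$ is. Let $E$ be the completion of $\Omega$ in the norm
\[
 \|\omega\|^2\ =\ \sum_{\g}\ w(g_1)\cdots w(g_m)\int_{P_\g}|\omega_\g|^2\,dt_1\cdots dt_m .
\]
Thus $E$ is the direct sum of the spaces of $L^2$ forms on the polytopes.

\begin{Prop}\label{P:discrete}
The differential $d$ of $\Omega$ is closable, and its closure makes $E$ a discrete Hilbert complex. The kernel of $d+d^*$ is spanned by the constant function $1$.
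\end{Prop}

\begin{proof}
Let $m\ge1$ and use the coordinates $v_j=t_{j+1}-t_j$, where $t_{m+1}=L$. Then $P_\g$ is a convex neighbourhood of $0$ in the orthant $\RR_+^m$, and $\p_0P_\g$ is its intersection with the boundary of the orthant. Divide the orthant into simplicial cones on which the gauge functions of $P_\g$ and of $[0,1]^m$ are both linear. Rescaling the edges of these cones gives a piecewise linear homeomorphism $P_\g\to[0,1]^m$ which takes $\p_0P_\g$ onto the union of the faces $v_j=0$.

The map $v\mapsto v-(\min_jv_j)(1,\dots,1)$ of the cube corresponds to a retraction $r_\g:P_\g\to\p_0P_\g$. On each affine piece, $r_\g$ followed by a gluing map is a submersion to the polytope of a shorter word. Hence $\omega\mapsto r_\g^*\omega$ is $L^2$-bounded and involves only shorter words. Put $r_\g^*\omega=0$ for the empty word. Then the operator
\[
 \omega\ \longmapsto\ (\omega_\g-r_\g^*\omega)_\g
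\]
is bounded and unipotent, and it commutes with $d$. By induction on $m$, it maps $\Omega$ onto the direct sum of the complexes of piecewise smooth forms on $P_\g$ with zero pull-back to $\p_0P_\g$. The empty word contributes $\CC$. It remains to show that the other summands are closable, with discrete and acyclic closures. We may check this on the cube.

Consider the $m$-th tensor power of the complex
\[
 d:\ \{\phi\in H^1[0,1]:\phi(0)=0\}\ \longrightarrow\ L^2[0,1]\,dv .
\]
It is discrete and acyclic. Its Laplacian has a basis of eigenforms which are products of factors $\sin(\lambda_jv_j)$ and $\cos(\lambda_jv_j)\,dv_j$, where $\cos\lambda_j=0$. These forms span a core and belong to our complex. Conversely, their normal components vanish on the faces $v_j=1$. By Stokes' formula, every form of our complex therefore lies in the domain of the tensor power. So the closure of our complex is this tensor power.
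\end{proof}

\subsection{The homotopy action}
For $s\ge0$ let $\phi_s:K\to K$ be the delay by $s$. It adds $s$ to every $t_j$ and forgets the jumps which reach $L$. For $g\in\Sigma$ and $y\in[1,2]$ let $\iota_{g,y}x$ be the path $\phi_2x$ with an additional jump by $g$ at the time $y$. For $g=1$ this is $\phi_2x$. Define
\[
 f_g\,\omega\ =\ \int_1^2\iota_{g,y}^*\,\omega\,dy .
\]
This is a chain map of $\Omega$, and $f_g1=1$. For $g\ne1$ let $\Pi_g$ be the projection of $E$ onto the components with first letter $g$. These projections are mutually orthogonal.

\begin{Prop}\label{P:action}
The maps $f_g$ extend to $E$ and have the following properties.
\begin{enumerate}
\item[(a)] $\|f_1\|\le3$. If $g\neq1$, then $f_g=f_g\Pi_g$ and $\|f_g\|\le5\,w(g)^{-1/2}$.
\item[(b)] The same bounds hold for the operators $\omega\mapsto\int_1^2 M_y\,\iota_{g,y}^*\omega\,dy$ on forms with values in a Hilbert space $H$, where $M_y(x)$ is any measurable family of contractions of $H$.
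\item[(c)] $f_1$ is homotopic to the identity. If $g,h,gh\in\Sigma$, then $f_hf_g$ is homotopic to $f_{gh}$. The norms of the homotopies are bounded independently of $L$.
\end{enumerate}
\end{Prop}

\begin{proof}
The jumps forgotten by $\phi_s$ lie in $[L-s,L]$. The total weight of all their possible labels and positions is at most $\sum_k s^k/k!=e^s$. On the remaining coordinates $\phi_s$ is a translation, and it takes $V$ to $V$. Hence
\begin{equation}\label{E:flow}
 \|\phi_s^*\|^2\ \le\ e^s .
\end{equation}
This gives the bound for $f_1$. If $g\ne1$, then $\iota_{g,y}$ takes $V$ to $V-\p_1$, and $|i_{\p_1}\omega|_0\le|\omega|_0$ because $|g|=1$. So $|\iota_{g,y}^*\omega|^2(x)\le3\,|\omega|^2(\iota_{g,y}x)$. Apply the Cauchy--Schwarz inequality in $y$ and regard $y$ as the first coordinate of the target polytope. We obtain
\[
 \|f_g\omega\|^2\ \le\ 3e^2\,w(g)^{-1}\,\|\Pi_g\omega\|^2 .
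\]
This proves (a). The estimates were pointwise, so they also prove (b).

The operator $\int_0^2\phi_s^*\,i_V\,ds$ is a homotopy from $1$ to $f_1$. Since $i_V^2=0$, formula \eqref{E:metric} gives $|i_V\omega|\le|\omega|$. By \eqref{E:flow} the homotopy has norm at most $2e$. This also settles the second claim of (c) when $g=1$ or $h=1$.

Suppose that $g,h\ne1$. For $z\in[1,2]$ and $1\le s\le z+2$ let $j_{s,z}x$ be the path $\phi_4x$ with additional jumps by $g$ at the time $s$ and by $h$ at the time $z+2$. Then $j_{y,z}=\iota_{g,y}\circ\iota_{h,z}$ for $y\in[1,2]$, and $j_{z+2,z}=\phi_2\circ\iota_{gh,z}$. Hence
\[
 \omega\ \longmapsto\ \int_1^2\!\!\int_1^2\!\!\int_y^{z+2}j_{s,z}^*(i_{\p_1}\omega)\,ds\,dy\,dz
\]
is a homotopy from $f_hf_g$ to $f_{gh}f_1$. We estimate it as in (a), with $s$ and $z+2$ as the first two coordinates of the target and with $V$ going to $V-\p_1-\p_2$. Its norm is at most an absolute constant times $(w(g)w(h))^{-1/2}$. Finally, $f_{gh}f_1$ is homotopic to $f_{gh}$ by the first claim of (c).
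\end{proof}

\section{A slowly varying map to $\ell^2(G)$}\label{S:map}

We regard $\RR[G]$ as a subspace of the real Hilbert space $\ell^2(G)$, with $G$ acting by left translations. Norms of differentials refer to the metric \eqref{E:metric}. Implied constants in this section depend only on $G$ and $\Sigma$.

\begin{Prop}\label{P:map}
Let $\eps>0$. For all large $L$ there is a map $\Psi:K\to\RR[G]$, smooth on every polytope and with values in the span of a finite subset of $G$, such that
\begin{enumerate}
\item[(a)] $|\Psi(x)+\Psi(x')|\ge1$ for all $x,x'\in K$;
\item[(b)] $|\Psi(\iota_{g,y}x)-g\Psi(x)|\le\eps$ for all $x\in K$, $g\in\Sigma$ and $y\in[1,2]$;
\item[(c)] the trace norm of $d\Psi$ is at most $\eps$ at every point.
\end{enumerate}
\end{Prop}

We first construct a map $\Phi$ for which $d\Phi$ has Hilbert--Schmidt norm $O(L^{-1/2})$. As the polytopes have dimension up to $L-1$, this bounds the trace norm only by a constant. The missing small factor comes from the fact that the image of $\Phi$ is thin.

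\subsection{The exponential embedding}
Choose $\beta>0$ with $\sum_\gamma e^{-\beta|\gamma|}<\infty$. Choose a smooth function $\psi\ge0$ supported in $[1/8,3/8]$ with $\int\psi^2=1$, and put $k(s)=L^{-1}\psi(s/L)^2$. For a step function $x$, for $0\le s\le L/2$ and for $\gamma\in G$ define
\[
 W_s(x,\gamma)=\int k(v-s)\dist(\gamma,x(v))\,dv,\qquad
 \nu_s(x,\gamma)=\frac{e^{-\beta W_s(x,\gamma)}}{\sum_{\gamma'}e^{-\beta W_s(x,\gamma')}},
\]
\[
 \Phi(x)(\gamma)\ =\ \Big(\int k(s)\,\nu_s(x,\gamma)\,ds\Big)^{1/2}.
\]
Then $\Phi(x)$ is a unit vector with positive coordinates. It depends only on the restriction of $x$ to $[L/4,3L/4]$, and $\Phi(gx)=g\Phi(x)$. On $P_\g$ we have
\begin{equation}\label{E:W}
 W_s(x,\gamma)\ =\ |\gamma|+\sum_j q(t_j-s)\,\Delta_j(\gamma),\qquad q(t)=\int_t^\infty k ,
\end{equation}
where $\Delta_j(\gamma)=\dist(\gamma,g_1\cdots g_j)-\dist(\gamma,g_1\cdots g_{j-1})$. Note that
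\[
 |\Delta_j|\le|g_j|,\qquad q'=O(L^{-1}),\qquad q''=O(L^{-2}).
\]
Formula \eqref{E:W} extends $\Phi|_{P_\g}$ to a map $\Phi_\g:\RR^m\to\ell^2(G)$. This map is smooth, because each derivative of $W_s$ is bounded uniformly in $s$ and $\gamma$.

\begin{Lem}\label{L:Phi}
The map $\Phi$ has the following properties.
\begin{enumerate}
\item[(a)] $|\Phi(\iota_{g,y}x)-g\Phi(x)|=O(L^{-1})$.
\item[(b)] $\|d\Phi\|_{HS}^2=O(L^{-1})$.
\item[(c)] There is a set $N\subset\RR[G]$ of at most $(16|\Sigma|)^L$ vectors such that every point of $\Phi(K)$ is at distance $O(L^{-1/2})$ from $N$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $0\le t\le2$ and $s$ in the support of $k$ we have $\nu_s(\phi_tx,\cdot)=\nu_{s-t}(x,\cdot)$. Apply the triangle inequality in $L^2(ds)$ for each $\gamma$ and sum over $\gamma$. This gives
\begin{equation}\label{E:shift}
 |\Phi(\phi_tx)-\Phi(x)|^2\ \le\ \int\Big(\sqrt{k(s+t)}-\sqrt{k(s)}\Big)^2ds\ =\ O(t^2L^{-2}).
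\end{equation}
The functions $\iota_{g,y}x$ and $g\,\phi_2x$ agree on $[2,L)$, so (a) follows.

By \eqref{E:W} we have $\p_jW_s=O(|g_j|/L)$, uniformly in $s$ and $\gamma$. The same bound then holds for $\p_j\log\nu_s$, for $\p_j\log\Phi(\cdot)(\gamma)$, and so for $|\p_j\Phi|$. By \eqref{E:shift} we have $|V\Phi|=O(L^{-1})$. Since $\sum|g_j|<L$,
\[
 \|d\Phi\|_{HS}^2\ =\ \sum_j|g_j|^{-1}|\p_j\Phi|^2+|V\Phi|^2\ =\ O(L^{-1}).
\]

For (c) we use random rounding, as in B.~Maurey's empirical method. Let $t\in P_\g$. Round each $t_j$ independently to one of the two neighbouring multiples $t_j'$ of $|g_j|^{-1}$, so that $t_j'$ has mean $t_j$. Mark by a prime the quantities computed at $t'$ from \eqref{E:W}. Then $X=W_s'-W_s$ is a sum of fewer than $L$ independent terms, each of size $O(L^{-1})$ and of mean $O(L^{-2})$. So $X=O(1)$ and $\mathbb E X^2=O(L^{-1})$, uniformly in $s$ and $\gamma$.

The vector $\sqrt{\nu_s'}$ is the normalization of $e^{-\beta X/2}\sqrt{\nu_s}$. Hence
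\[
 \big|\sqrt{\nu'_s}-\sqrt{\nu_s}\big|^2\ \le\ 4\sum_\gamma\nu_s\,(e^{-\beta X/2}-1)^2\ =\ O\Big(\sum_\gamma\nu_sX^2\Big),
\]
and therefore
\[
 \mathbb E\,|\Phi_\g(t')-\Phi_\g(t)|^2\ \le\ \int k(s)\,\mathbb E\big|\sqrt{\nu'_s}-\sqrt{\nu_s}\big|^2ds\ =\ O(L^{-1}).
\]
So some rounding satisfies $|\Phi_\g(t')-\Phi_\g(t)|=O(L^{-1/2})$.

It remains to count the pairs $(\g,t')$. There are at most $(2|\Sigma|)^L$ admissible words. The integer parts of the $t_j$ form a monotone sequence, which can be chosen in at most $4^L$ ways. Given these, there are at most $\prod(|g_j|+1)\le2^L$ choices of $t'$. We obtain $N$ by approximating each $\Phi_\g(t')$ within $L^{-1/2}$ by a vector of finite support.
\end{proof}

The next lemma uses the regularization of J.-M.~Lasry and P.-L.~Lions \cite{LL}. The integration over scales is modelled on the relation between entropy and mean square error \cite{GSV}.

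\begin{Lem}\label{L:denoise}
Let $N$ be a nonempty finite subset of a real Hilbert space $H$ with $|N|\le e^h$, $h>0$, and let $0<\delta<1$. There is a smooth map $\Theta$ from $H$ to the convex hull of $N$ such that, at every point $\xi$ within distance $\delta$ of $N$,
\[
 |\Theta(\xi)-\xi|^2\ \le\ \frac1{\log(1/\delta)},\qquad
 \|d\Theta\|_{HS}^2\ \le\ \frac{2h}{\log(1/\delta)} .
\]
\end{Lem}

\begin{proof}
For $\lambda>0$ and $\zeta\in H$ put
\[
 A_\lambda(\zeta)\ =\ -\lambda\log\Big(\frac1{|N|}\sum_{v\in N}e^{-|\zeta-v|^2/2\lambda}\Big)\ \ge\ 0 .
\]
Consider the probability measure on $N$ proportional to $e^{-|\zeta-v|^2/2\lambda}$. Let $b$ be its mean and $\lambda M$ its covariance operator. Then $\nabla A_\lambda=\zeta-b$ and $db/d\zeta=M\ge0$. Define
\[
 F_\lambda(\xi)\ =\ \max_\zeta\big(A_\lambda(\zeta)-|\zeta-\xi|^2\big).
\]
The function under the maximum has Hessian $-1-M$. So the maximum is attained at a unique point $\zeta$. It is determined by the equation $\zeta+b=2\xi$ and depends smoothly on $(\xi,\lambda)$. From now on $b=b_\lambda(\xi)$ and $M$ are evaluated at this point. Set
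\[
 e_\lambda\ =\ |b-\xi|^2+\tfrac12\lambda\Tr M .
\]
Differentiating the equation $\zeta+b=2\xi$ in $\xi$ gives $db_\lambda=2M(1+M)^{-1}$. Hence
\begin{equation}\label{E:db}
 \|db_\lambda\|_{HS}^2\ \le\ \Tr M\ \le\ 2e_\lambda/\lambda .
\end{equation}
The mean of $|\zeta-v|^2$ is $|\zeta-b|^2+\lambda\Tr M$, and $\zeta-b=2(\zeta-\xi)=2(\xi-b)$. As $\zeta$ is a critical point, it follows that
\begin{equation}\label{E:dF}
 \frac{\p}{\p\lambda}\,\frac{F_\lambda(\xi)}{\lambda}
 \ =\ -\frac{\frac12|\zeta-b|^2+\frac12\lambda\Tr M-|\zeta-\xi|^2}{\lambda^2}
 \ =\ -\frac{e_\lambda}{\lambda^2}.
\end{equation}

Suppose now that $|\xi-v|\le\delta$ for some $v\in N$. For every $\zeta\in H$ we have
\[
 A_\lambda(\zeta)\ \le\ \tfrac12|\zeta-v|^2+\lambda h\ \le\ |\zeta-\xi|^2+\delta^2+\lambda h .
\]
Thus $0\le F_\lambda(\xi)\le\delta^2+\lambda h$. Let $m$ be the probability measure $d\lambda/(2\lambda\log(1/\delta))$ on the interval $[\delta^2/h,1/h]$. Integrating \eqref{E:dF} over this interval gives
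\[
 \int\frac{e_\lambda}{\lambda}\,dm\ \le\ \frac{h}{\log(1/\delta)} .
\]
Put $\Theta=\int b_\lambda\,dm$. Both estimates follow by convexity, the first from $|b-\xi|^2\le e_\lambda\le e_\lambda/(\lambda h)$ and the second from \eqref{E:db}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:map}]
Apply Lemma~\ref{L:denoise} to the set $N$ of Lemma~\ref{L:Phi}, with $h=L\log(16|\Sigma|)$ and $\delta=O(L^{-1/2})$. Put $\Psi=\Theta\circ\Phi$. Then $|\Psi-\Phi|=O((\log L)^{-1/2})$. Since $|\Phi(x)+\Phi(x')|\ge\sqrt2$, this gives (a). Together with Lemma~\ref{L:Phi}(a) it gives (b). The trace norm of $d\Psi$ is at most
\[
 \|d\Theta\|_{HS}\,\|d\Phi\|_{HS}\ =\ O\big((L/\log L)^{1/2}\cdot L^{-1/2}\big),
\]
which gives (c).
\end{proof}

\section{Localization of $K$-theory classes}

In this section $G$ is a countably infinite group. We give a sufficient condition for an element of $K_0(B\rtimes G)$ to lie in the image of the assembly map.

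\subsection{The algebra of a Euclidean space}
We recall the construction of \cite{HKT,HK}. For a finite dimensional subspace $U\subset\RR[G]$ let
\[
 \A(U)\ =\ C_0(\RR)\,\widehat\otimes\,C_0(U,\operatorname{Cliff}U),
\]
where $C_0(\RR)$ is graded by parity. The Clifford generators $c(v)$, $v\in U$, are self-adjoint multipliers with $c(v)^2=|v|^2$. If $s\in\RR$ and $\xi\in U$ are the coordinates, then $X=s\widehat\otimes1+1\widehat\otimes c(\xi)$ is an unbounded self-adjoint multiplier with resolvent in $\A(U)$, and
\begin{equation}\label{E:square}
 (X-c(v))^2\ =\ s^2+|\xi-v|^2 .
\end{equation}
The algebras $\A(U)$ form a direct system, whose maps are nondegenerate and compatible with $X$ and $c(v)$. Let $\A$ be the limit. It is nuclear, $G$ acts on it, $X$ is invariant, and $g(c(v))=c(gv)$. From now on we forget the grading of $\A$. We use two known theorems.

\begin{enumerate}
\item[(I)] The homomorphism $C_0(\RR)\to\A$, $\chi\mapsto\chi(X)$, has a left inverse in $G$-equivariant $E$-theory \cite{HKT,HK}. This holds for every action by linear isometries; no properness is needed.
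\item[(II)] The assembly map is natural with respect to $E$-theory morphisms of the coefficient algebra. It is bijective if the coefficient algebra is proper, that is, if it is a $G$-$C_0(Z)$-algebra for a locally compact proper $G$-space $Z$ \cite{GHT}.
\end{enumerate}

Let $Y$ be a compact space and let $E$ be a separable Hilbert space with a unital representation of $C(Y)$. Let $\Xi:Y\to\RR[G]$ be continuous, with values in the span of a finite subset of $G$. It defines a multiplier
\[
 c(\Xi)\ =\ \sum_{\gamma}\Xi_\gamma\otimes c(\gamma)
\]
of the algebra $\LL(E)\otimes((\A\otimes B)\rtimes G)$. The elements of $\LL(E)\otimes(B\rtimes G)$ also act as multipliers of this algebra, and they commute with $X$.

\begin{Prop}\label{P:local}
Suppose that $|\Xi|\ge1$ everywhere. Let $p_\pm\in\LL(E)\otimes(B\rtimes G)$ be projections whose difference lies in $\KK(E)\otimes(B\rtimes G)$. If
\[
 \|[p_\pm,c(\Xi)]\|\ <\ 1/4,
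\]
then $[p_+]-[p_-]$ lies in the image of $\mu$.
\end{Prop}

\begin{proof}
Consider the elements $\chi(X-c(v))$, where $v\in G\cdot\Xi(Y)$ and $\chi$ is an even function supported in $(-1/2,1/2)$. By \eqref{E:square} they are central in $\A$. They generate a $G$-invariant subalgebra $C_0(Z)$. Let $Z_0\subset Z$ be the open set on which some generator with $v\in\Xi(Y)$ is nonzero. The translates of $Z_0$ cover $Z$.

For all but finitely many $g$ the sets $\Xi(Y)$ and $g\,\Xi(Y)$ are orthogonal, and hence at distance at least $\sqrt2$. For these $g$ formula \eqref{E:square} gives $Z_0\cap gZ_0=\emptyset$. So $G$ acts properly on $Z$, and the ideal $I=C_0(Z)\A$ is a proper algebra.

Let $R=((\A/I)\otimes B)\rtimes G$ and $C=c(\Xi)$. We work with multipliers of $\LL(E)\otimes R$. Every function $\chi$ supported in $(-1/2,1/2)$ is a multiple of an even one. Hence $\chi(X-c(\Xi(y)))\in I$ for all $y$, so the spectrum of $X-C$ does not meet $(-1/2,1/2)$.

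Choose a continuous function $\theta:\RR\to S^1$ of winding number one which equals $1$ outside $[-1/4,1/4]$. For $0\le t\le1$ define the unitaries
\[
 W_t^\pm\ =\ 1+p_\pm\big(\theta(X-t\,p_\pm Cp_\pm)-1\big).
\]
They are norm continuous in $t$ and lie in $1+\LL(E)\otimes R$. The projections $p_+$ and $p_-$ induce the same multiplier of the quotient by $\KK(E)\otimes R$. Therefore $W_t^+(W_t^-)^*\in1+\KK(E)\otimes R$. For $t=0$ this unitary represents the image of $[p_+]-[p_-]$ under
\[
 K_0(B\rtimes G)\ \cong\ K_1\big((C_0(\RR)\otimes B)\rtimes G\big)\ \to\ K_1\big((\A\otimes B)\rtimes G\big)\ \to\ K_1(R).
\]
For $p=p_\pm$ the operator $X-pCp-(1-p)C(1-p)$ differs from $X-C$ by less than $1/4$ in norm. So its spectrum does not meet $[-1/4,1/4]$, and $W_1^\pm=1$. Thus the image in $K_1(R)$ is zero.

The full crossed product is an exact functor. Hence the image of our class in $K_1((\A\otimes B)\rtimes G)$ comes from $K_1((I\otimes B)\rtimes G)$. By (II) it lies in the image of the assembly map with coefficients $\A\otimes B$. Now apply the left inverse from (I), tensored with $B$, and use the naturality of the assembly map.
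\end{proof}

\section{The signature theorem}

We now combine the constructions of the previous sections.

\begin{Thm}\label{T:main}
Let a countable group $G$ act on a separable unital $C^*$-algebra $B$, and let $a=a^*$ be an invertible element of $\ell^1(G,B)$. Then $\Sign(a)\in K_0(B\rtimes G)$ lies in the image of the assembly map.
\end{Thm}

The proof occupies the rest of this section.

\subsection{The choice of the weight}
The signature does not change under small self-adjoint perturbations. So we may assume that $a$ has finite support. Choose $b=b^*$ of finite support such that $r=ab-1$ satisfies $\|r\|_1\le1/400$. Let $F\ni1$ be a finite symmetric set containing the supports of $a$ and $b$, and put $\Sigma=F\cdot F$. By naturality of $\mu$ we may replace $G$ by the subgroup generated by $\Sigma$. If this group is finite, then $\mu$ is bijective. So we assume that it is infinite.

Choose a positive function $w$ on $G\setminus\{1\}$ such that
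\begin{equation}\label{E:w}
 \sum_g w(g)\le1,\qquad w(g)=w(g^{-1})\ \ge\ 100\,\big(\|r_g\|+\|r_{g^{-1}}\|\big).
\end{equation}
Let $(E,d)$ be the complex of Section~\ref{S:paths}. From now on implied constants may depend on $a$, $b$, $\Sigma$ and $w$, but not on $L$.

\subsection{The transfer}
Let $\kappa$ be the grading operator of $E$. On $\widetilde E=E\otimes E$ consider
\[
 \p=d\otimes1+\kappa\otimes d^*,\qquad D=\p+\p^*=(d+d^*)\otimes1+\kappa\otimes(d+d^*).
\]
By Proposition~\ref{P:discrete} this complex is discrete and $\ker D$ is spanned by $1\otimes1$. For forms $\omega,\eta$ of degrees $i,j$ put
\[
 J(\omega\otimes\eta)\ =\ (-1)^{ij+i+j}\,\eta\otimes\omega .
\]
Then $J$ is a self-adjoint unitary and $J\p J=-\p^*$. For $g\in\Sigma$ the operator
\[
 T_g\ =\ f_{g^{-1}}\otimes f_g^*
\]
is a chain map of $(\widetilde E,\p)$, and $JT_gJ=T_{g^{-1}}^*$. By Proposition~\ref{P:action} we have $T_1\simeq1$, and $T_gT_h\simeq T_{gh}$ for $g,h\in F$. All these maps and homotopies have norm $O(1)$.

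For $z\in\ell^1(G,B)$ supported in $\Sigma$ put
\[
 T(z)\ =\ \sum_g T_g\otimes z_gu_g\ \in\ \LL(\widetilde E)\otimes(B\rtimes G).
\]
Since $a=a^*$, the operator $S=JT(a)$ is self-adjoint. It is a chain map from $\p$ to $-\p^*$.

\begin{Lem}\label{L:gap}
The operators $D\pm S$ are invertible and $\|(D\pm S)^{-1}\|=O(1)$. The projections $p_\pm=P(D\pm S)$ satisfy $[p_+]-[p_-]=\Sign(a)$.
\end{Lem}

\begin{proof}
For $g\ne1$, Proposition~\ref{P:action}(a) gives
\[
 T_g=(1\otimes\Pi_g)\,T_g\,(\Pi_{g^{-1}}\otimes1),\qquad\|T_g\|\le25/w(g).
\]
So these operators have mutually orthogonal initial spaces and mutually orthogonal ranges. By \eqref{E:w},
\[
 \|T(r)\|\ \le\ 9\,\|r_1\|+\max_{g\ne1}\frac{25\,\|r_g\|}{w(g)}\ \le\ \frac12 .
\]
The same bound holds for $r^*=ba-1$. Thus $1+T(r)$ and $1+T(r^*)$ are chain isomorphisms whose inverses have norm at most $2$. We have
\[
 T(a)T(b)\simeq1+T(r),\qquad T(b)T(a)\simeq1+T(r^*),
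\]
with homotopies of norm $O(1)$. So $T(a)$ has a left and a right homotopy inverse. Either of them is then a two-sided homotopy inverse, and all the norms involved are $O(1)$. Now apply Proposition~\ref{P:sig}. Since $f_g1=1$ and $J(1\otimes1)=1\otimes1$, the compression of $S$ to $\ker D$ equals $a$.
\end{proof}

\subsection{End of the proof}
Let $\eps>0$, let $L$ be large, and let $\Psi$ be the map of Proposition~\ref{P:map}. Let $Y$ be the disjoint union of the products $P_\g\times P_{\g'}$, and put
\[
 \Xi(x,x')=\Psi(x)+\Psi(x'),\qquad C=c(\Xi).
\]
Then $|\Xi|\ge1$, and $C$ commutes with $J$ because $\Xi$ is symmetric. We compute norms in a faithful representation of $(\A\otimes B)\rtimes G$.

Multiplication by a coordinate of $\Psi$ preserves $\Omega$. At a given point let $d\Psi=\sum s_i\,\alpha_i\otimes v_i$ be a singular value decomposition, with unit covectors $\alpha_i$ and unit vectors $v_i$. At this point $[d,c(\Psi)]$ acts as $\sum s_i\,(\alpha_i\wedge)\otimes c(v_i)$. Its norm is at most $\sum s_i\le\eps$. Passing to adjoints gives the same bound for $d^*$. Hence $C$ preserves the domain of $D$, and
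\[
 \|[D,C]\|\ \le\ 4\eps .
\]

Next, for $g\in\Sigma$ we have
\[
 f_g\,c(\Psi)-c(g\Psi)f_g\ =\ \int_1^2c(\Psi\circ\iota_{g,y}-g\Psi)\,\iota_{g,y}^*\,dy .
\]
By Propositions~\ref{P:action}(b) and \ref{P:map}(b) this operator has norm $O(\eps)$. So does its adjoint $c(\Psi)f_g^*-f_g^*c(g\Psi)$. In the same way $f_{g^{-1}}c(g\Psi)-c(\Psi)f_{g^{-1}}$ has norm $O(\eps)$. Since $u_gc(v)=c(gv)u_g$, it follows that
\[
 [T_g\otimes a_gu_g,\,C]\ =\ \big(T_g\,c(g\Xi)-c(\Xi)\,T_g\big)\,a_gu_g\ =\ O(\eps).
\]
Thus $\|[D\pm S,C]\|=O(\eps)$. By \eqref{E:sgn} and Lemma~\ref{L:gap},
\[
 \|[p_\pm,C]\|\ \le\ \tfrac12\,\|(D\pm S)^{-1}\|\ \|[D\pm S,C]\|\ =\ O(\eps).
\]
The implied constant does not depend on $L$. So for small $\eps$ this norm is less than $1/4$. Proposition~\ref{P:local} and Lemma~\ref{L:gap} now prove Theorem~\ref{T:main}.\qed

\section{$L^2$ signatures and spectral density functions}

Let $\tau$ be a tracial state on $C^*G$. For an invertible hermitian matrix $a$ over $\ell^1(G)$ put $\sign_\tau(a)=\tau_*\Sign(a)\in\RR$. The von Neumann trace gives the $L^2$ signature. The trivial representation gives the signature of the complex matrix $\bar a=\sum a_g$.

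\begin{Thm}\label{T:trace}
The number $\sign_\tau(a)$ depends only on the values of $\tau$ on the elements of finite order of $G$. In particular, if $G$ is torsion free, then $\sign_\tau(a)=\sign(\bar a)$ for every $\tau$.
\end{Thm}

\begin{proof}
By Theorem~\ref{T:main} it suffices to prove that $\tau_*\circ\mu$ depends only on these values. This is a known form of Atiyah's theorem, and we recall the reason. By \cite{BHS}, the image of $\mu$ consists of the indices of invariant Dirac type operators on manifolds with a proper cocompact isometric action of $G$. Such an index is a difference of two idempotents which differ by an invariant smoothing operator, with kernel supported arbitrarily close to the diagonal. Its $\tau$-trace is a finite sum $\sum_g c_g\tau(g)$, in which $c_g$ does not depend on $\tau$ and involves only the values of the kernel on the graph of $g$. By properness and cocompactness, the elements of infinite order move all points by at least a fixed positive distance. So we may arrange that $c_g=0$ for these elements.
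\end{proof}

Applying the theorem to $a-\lambda$ we obtain:

\begin{Cor}\label{C:gap}
Let $G$ be torsion free and let $a$ be a hermitian matrix over $\ell^1(G)$. Suppose that $\lambda\in\RR$ and that $a-\lambda$ is invertible over $\ell^1(G)$. Then the value at $\lambda$ of the spectral density function of $a$ is an integer. It equals the number of eigenvalues of $\bar a$ below $\lambda$.
\end{Cor}

This applies, for example, to the combinatorial Laplacians of a $G$-covering of a finite complex, where $\bar a$ is the Laplacian of the base.

Over a ring containing $1/2$, every $2k$-dimensional symmetric Poincar\'e complex of finitely generated free modules is cobordant to a nonsingular $(-1)^k$-hermitian form on a free module \cite{Ra}. For odd $k$ we multiply the form by $i$. Signatures are cobordism invariant, so Theorem~\ref{T:trace} gives:

\begin{Cor}\label{C:poinc}
Let $G$ be torsion free. The $\tau$-signature of an even dimensional, finitely generated free, symmetric Poincar\'e complex over $\ell^1(G)$ does not depend on $\tau$. In particular, the $L^2$ signature of a $G$-covering of a finite oriented Poincar\'e complex equals the signature of the base.
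\end{Cor}

\begin{Rem}
One cannot replace $\ell^1(G)$ in Theorem~\ref{T:trace} by the full or the reduced $C^*$-algebra. If $G$ is infinite and has property (T), and $p\in C^*G$ is the Kazhdan projection, then $2p-1$ has $L^2$ signature $-1$ and ordinary signature $1$. If $p\in C_r^*G$ is the projection constructed in \cite{OA1}, then $2p-1$ has $L^2$ signature strictly between $-1$ and $1$.
\end{Rem}

\section{Homotopy invariance of rho invariants}

In this section we deduce the conjectures of Mathai and Weinberger. The reduction to signatures by bordism and the use of acyclic groups follow \cite{We,CW}.

\subsection{The setting}
Let $M$ be a closed oriented Riemannian manifold of odd dimension with a map $u:M\to BG$. Let $\eta$ be the eta invariant of the odd signature operator of $M$. Let $\eta_\pi$ be its twist by a representation $\pi:G\to U(n)$, and let $\eta_{(2)}$ be the $L^2$ eta invariant of the $G$-covering. The \emph{rho invariants}
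\[
 \rho_\pi(M,u)=\eta_\pi-n\,\eta,\qquad\rho_{(2)}(M,u)=\eta_{(2)}-\eta
\]
do not depend on the metric. We use the following standard facts \cite{APS,CG,LS}.
\begin{enumerate}
\item[(i)] If $M=\p W$ over $BG$, then, up to a universal sign, $\rho_\pi=\sign_\pi W-n\sign W$ and $\rho_{(2)}=\sign^{(2)}W-\sign W$.
\item[(ii)] $\rho_{(2)}$ does not change if $G$ is embedded in a larger group.
\item[(iii)] Taking the product of $M$ with a closed oriented manifold $Q$ of dimension divisible by $4$ multiplies both invariants by $\sign Q$.
\end{enumerate}
A map $f:M'\to M$ of closed connected oriented manifolds of the same dimension is an \emph{$\ell^1$ equivalence} if it has degree one and induces a homotopy equivalence of the cellular chain complexes with coefficients in $\ell^1(G)$. Every orientation preserving homotopy equivalence is such a map.

\begin{Lem}\label{L:KT}
Let $G$ be countable and torsion free, and let $\pi:G\to\Lambda$ be a homomorphism. Suppose that $z\in H_*(G;\QQ)$ and $\pi_*z=0$. Then $G$ embeds in a countable torsion free group $A$ such that $\pi$ extends to $A$ and $z$ vanishes in $H_*(A;\QQ)$.
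\end{Lem}

\begin{proof}
There are finite connected simplicial complexes $X\subset Y$, with compatible maps $X\to BG$ and $Y\to B\Lambda$, such that $z$ comes from a class in $H_*(X;\QQ)$ which vanishes in $Y$. Apply the Kan--Thurston construction, in the form given in \cite{Le}, to $X$, to $Y$ and to the cone $CX$. It replaces them by finite aspherical complexes which map to them by homology isomorphisms, and it turns inclusions into $\pi_1$-injective maps. We obtain torsion free groups $\Gamma_Y\supset\Gamma_X\subset\Gamma_{CX}$, with $\Gamma_{CX}$ acyclic, and compatible homomorphisms $\Gamma_X\to G$ and $\Gamma_Y\to\Lambda$.

The map $\Gamma_X\to G\times\Gamma_{CX}$ is injective. So the group
\[
 A\ =\ (G\times\Gamma_{CX})*_{\Gamma_X}\Gamma_Y
\]
is torsion free, contains $G$, and maps to $\Lambda$. Since $\Gamma_{CX}$ is acyclic, the image of $z$ in $H_*(G\times\Gamma_{CX};\QQ)$ comes from a class of $\Gamma_X$ which vanishes in $\Gamma_Y$.
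\end{proof}

\begin{Thm}\label{T:rho}
Let $G$ be a countable torsion free group, and let $M$ be a closed connected oriented smooth manifold of odd dimension with a map $u:M\to BG$. Let $f:M'\to M$ be an orientation preserving homotopy equivalence or, more generally, an $\ell^1$ equivalence. Then
\[
 \rho_{(2)}(M',u\circ f)=\rho_{(2)}(M,u),\qquad\rho_\pi(M',u\circ f)=\rho_\pi(M,u)
\]
for every finite dimensional unitary representation $\pi$ of $G$.
\end{Thm}

\begin{proof}
For a closed oriented manifold $N$ mapped to a classifying space, let $\mathfrak L(N)$ be the image in rational homology of the Poincar\'e dual of its Hirzebruch $L$-class. Put $\Lambda=\pi(G)$. The map $f$ is an equivalence of Poincar\'e complexes over $C^*_r\Lambda$, so the signature operators of $M$ and $M'$ have the same index in $K_1(C_r^*\Lambda)$ \cite{HR1}. The reduced assembly map is injective for countable linear groups \cite{GHW}. Hence $z=\mathfrak L(M)-\mathfrak L(M')$ vanishes in $H_*(\Lambda;\QQ)$. By Lemma~\ref{L:KT} and (ii) we may enlarge $G$ and assume that $z=0$.

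Choose manifolds $N_i\to BG$ whose fundamental classes form a basis of $H_*(G;\QQ)$. They form a basis of $\Omega^{SO}_*(BG)\otimes\QQ$ over $\Omega_*^{SO}\otimes\QQ$, and the classes $\mathfrak L(N_i)$ are linearly independent. Write $[M]-[M']=\sum[N_i]\times q_i$. Then
\[
 0\ =\ z\ =\ \sum_i\sign(q_i)\,\mathfrak L(N_i),
\]
so every $q_i$ has signature zero.

By a theorem of P.~Kahn \cite{Ka}, the only rational combinations of Pontryagin numbers which are oriented homotopy invariants are the multiples of the signature. Equivalently, the classes of signature zero are spanned over $\QQ$ by the differences of oriented homotopy equivalent manifolds. Hence for some $k\ge1$ there is a bordism $W$ over $BG$ between
\[
 M_0=kM\sqcup\bigsqcup_iN_i\times Q_i\qquad\text{and}\qquad M_1=kM'\sqcup\bigsqcup_iN_i\times Q_i',
\]
where the unions are finite and $Q_i'$ is oriented homotopy equivalent to $Q_i$. By (iii) it suffices to show that $M_0$ and $M_1$ have the same rho invariants. By (i) it suffices to show that $\sign_\tau W$ does not depend on the tracial state $\tau$.

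There is a map $f_1:M_1\to M_0$ over $BG$ which is an $\ell^1$ equivalence on every component. The chain complex of its mapping cylinder is a Poincar\'e cobordism over $\ell^1(G)$, and the inclusions of both ends are chain equivalences. So all its signatures vanish. Glue this cylinder to $W$ along both ends. We obtain a Poincar\'e complex over $\ell^1(G)$ whose $\tau$-signature is $\sign_\tau W$, by Novikov additivity (cf.\ \cite{LS}). By Corollary~\ref{C:poinc} this number does not depend on $\tau$.
\end{proof}

Chang and Weinberger \cite{CW} showed that if $\dim M=4k-1\ge7$ and $\pi_1(M)$ has torsion, then the Cheeger--Gromov invariant of the universal covering takes infinitely many values on the homotopy type of $M$. In these dimensions it is therefore constant on the oriented homotopy type of $M$ if and only if $\pi_1(M)$ is torsion free.

\end{document}
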